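\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BM}{\mathbb{M}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GM}{\mathrm{GM}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Mer}{\mathrm{Mer}}
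\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bs}{\backslash}
\newcommand{\lra}{\longrightarrow}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{A converse to $p$-adic uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The theory of $p$-adic uniformization grew out of two theorems about Drinfeld's halfplane $\Omega^2_L$ over a $p$-adic field $L$. Mumford \cite{Mu} proved that $\Gamma\bs\Omega^2_L$ is a projective curve for \emph{every} torsion-free lattice $\Gamma\subset\PGL_2(L)$. Cherednik \cite{Ch} proved that, when $\Gamma$ is an \emph{arithmetic} lattice defined by congruence conditions, this curve is a Shimura curve.

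Cherednik's theorem has been carried very far. Drinfeld \cite{Dr}, Rapoport and Zink \cite{RZ}, Varshavsky \cite{Va}, Kudla and Rapoport \cite{KR}, and Kudla, Rapoport and Zink \cite{KRZ} treated Shimura varieties which are quotients of products of Drinfeld spaces. Such varieties are rare. In general it is only an open subset, the basic locus, that is uniformized. It is a finite union of quotients $\Gamma\bs M$, where $M$ is a Rapoport--Zink space or a local Shimura variety, and $\Gamma$ is an arithmetic lattice in a $p$-adic group $J$ acting on $M$. This is now known for all Shimura varieties of abelian type \cite{RZ, Sh, DHKZ, ShW}.

In this paper we ask what becomes of Mumford's theorem in this generality. The quotient $\Gamma\bs M$ exists for every lattice $\Gamma$. If $J$ has rank one, then torsion-free lattices are free groups which move in continuous families, exactly as in Mumford's case, and most of them are not arithmetic \cite{Lu}. Do they uniformize anything algebraic? We show that they do not. The existence of a single non-constant automorphic function forces $\Gamma$ to be arithmetic.

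Here is the simplest case. Let $p$ be odd, and let $\CN$ be the formal moduli space of principally polarized $p$-divisible groups with an action of $\BZ_{p^2}$ of signature $(2,1)$, framed by a quasi-isogeny of height zero to a supersingular one. It is formally smooth of relative dimension $2$ over $\breve\BZ_p$, and its reduced locus is a connected union of Fermat curves \cite{Vo}. The group $\mathrm{SU}_3(\BQ_p)$ acts on it. For suitable arithmetic $\Gamma$, the quotient $\Gamma\bs\CN$ is a connected component of the completion of a Picard modular surface along its supersingular locus.

\begin{theorem}\label{thmA}
Let $\Gamma\subset \mathrm{SU}_3(\BQ_p)$ be a torsion-free lattice which is not arithmetic. Then every meromorphic function on the geometric generic fiber of $\Gamma\bs\CN$ is constant. In particular, $\Gamma\bs\CN$ is not the completion of a separated $\breve\BZ_p$-scheme of finite type along a closed subscheme.
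\end{theorem}

We next state the general theorem. Let $(G,b,\mu)$ be a local Shimura datum over $\BQ_p$, with $G$ adjoint and $\BQ_p$-simple, $b$ basic and $\mu$ non-trivial. Let $J=J_b$ be the associated inner form of $G$. \emph{We assume throughout that $G$ and $J$ are both isotropic.} Let $G^+\subset G(\BQ_p)$ and $J^+\subset J(\BQ_p)$ be the images of the groups of rational points of the simply connected covers; they have finite index. For an open compact subgroup $K\subset G^+$, let $M_K$ be a connected component of the local Shimura variety of level $K$ over $C=\BC_p$, and let $d$ be its dimension. Fix a torsion-free lattice $\Gamma\subset J^+$, and put
\[
S_K=\Gamma\bs M_K .
\]

\begin{theorem}\label{thmB}
Suppose that $G$ is of type $A$, $B$ or $C$. The following conditions are equivalent.
\begin{enumerate}
\item[(i)] The lattice $\Gamma$ is arithmetic.
\item[(ii)] There is a non-constant meromorphic function on $S_K$.
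\item[(iii)] There are $d$ algebraically independent meromorphic functions on $S_K$.
\item[(iv)] Some positive power of the canonical bundle of $S_K$ has a non-zero section.
\end{enumerate}
In particular, if $S_K$ is isomorphic to an open subset of an algebraic variety, then $\Gamma$ is arithmetic.
\end{theorem}

The new assertion is that (ii) or (iv) implies (i). It is of interest when $J$ has rank one, since otherwise (i) always holds by Margulis's theorem \cite{Ma}. Besides the case of Theorem \ref{thmA}, this covers the spaces which uniformize the supersingular loci of the Siegel varieties of genus $2$ and $3$, of Hilbert modular varieties of even dimension at an inert prime, and of unitary Shimura varieties of signature $(3,1)$ at an inert prime of good reduction. Mumford's theorem shows that the hypothesis on $G$ cannot simply be dropped: for Drinfeld's halfplane, $G$ comes from a division algebra.

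Most of the proof is independent of the type of $G$, and gives the following result.

\begin{theorem}\label{thmC}
Let $G$ be of any type, and let $K$ be torsion-free. Fix an isomorphism $C\simeq\BC$. The field of meromorphic functions on $S_K$ is either $C$, or the function field of the quotient of a bounded symmetric domain of dimension $d$ by an arithmetic group.
\end{theorem}

Note that the datum $(G,b,\mu,\Gamma)$ involves no number field; one has to be constructed. We use both period maps of the local Shimura variety. The isotropy of $J$ implies that the image of the Hodge--Tate period map contains many rational curves. From this we deduce that $S_K$ is pseudoconcave, so that its meromorphic functions behave like those on a proper variety. The isotropy of $G$ implies the same for the image of the Grothendieck--Messing period map. This shows that the tower $(S_K)_K$ has no Hecke invariant differentials. If there are non-constant functions, we obtain a tower of algebraic varieties with an action of $G^+$, which we regard as complex varieties. In the absence of invariant differentials, harmonic maps show that the monodromy of this tower is rigid and integral, and underlies a variation of Hodge structure. Its period map identifies the tower with a tower of locally symmetric varieties. Finally we return to $C$ and recognize $\Gamma$ in the uniformization of the basic locus.

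Several of these ideas have a history. The argument which bounds the number of functions on a pseudoconcave space is due to Siegel and Andreotti \cite{An}, and it has an analogue for formal schemes \cite{HM}. The spaces of Theorem \ref{thmA} may be compared with Rossi's pseudoconcave surfaces which cannot be compactified \cite{Ro}. The use of a group acting on a tower of function fields to pass between a $p$-adic and a complex uniformization goes back to Piatetski-Shapiro and Shafarevich \cite{PS}, Ihara, Cherednik and Varshavsky. Our passage from boundedness to rigidity and then to Hodge structures follows Simpson \cite{Si}, Gromov and Schoen \cite{GS}, and Corlette and Simpson \cite{CoS}. Proper quotients of period domains themselves, rather than of their coverings $M_K$, are studied in \cite{PV, Shr}. We know of no earlier result on the algebraicity of $\Gamma\bs M_K$ for non-arithmetic $\Gamma$ when $d>1$.

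The paper is arranged as follows. Section \ref{sec2} collects the facts on local Shimura varieties that we need. In section \ref{sec3} we find rational curves in the two period domains, and in section \ref{sec4} we use them to prove finiteness theorems for $S_K$. In section \ref{sec5} we construct the tower of algebraic varieties. Section \ref{sec6} contains its complex uniformization and the proof of Theorem \ref{thmC}. In section \ref{sec7} we prove Theorems \ref{thmB} and \ref{thmA}, and list the cases which remain open. The appendix, section \ref{sec8}, proves an inequality for functions on affinoid curves.

\medskip

\noindent{\bf Notation.} We fix an isomorphism $C\simeq\BC$, and use it to identify varieties over these two fields. Analytic spaces over $C$ are Berkovich spaces, and by a point of a diamond we mean a point of rank one. For a smooth connected analytic space $S$, we write $\Mer(S)$ for its field of meromorphic functions.

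\section{Local Shimura varieties and their quotients}\label{sec2}

Write $G=\Res_{L/\BQ_p}G_0$ and $J=\Res_{L/\BQ_p}J_0$, with $G_0$ and $J_0$ absolutely simple. The subgroups $G^+$ and $J^+$ are open. Since $G$ is isotropic, $G^+$ is not compact, and it is simple as an abstract group. Every lattice in $J(\BQ_p)$ is cocompact and, since $J$ is isotropic, Zariski dense in $J$. For these facts see \cite{Ma}.

\begin{definition}\label{defarith}
A lattice in $J(\BQ_p)=J_0(L)$ is \emph{arithmetic} if it is commensurable with the group of $\fp$-arithmetic points of an adjoint group $I$ over a totally real field $F$. Here $\fp$ is a place of $F$ with $F_\fp=L$, the group $I(F\otimes\BR)$ is compact, and $I_{F_\fp}$ is identified with $J_0$ by some isomorphism.
\end{definition}

Let $M_\infty$ be the local Shimura variety of infinite level over $C$, cf. \cite{SW}, Lectures 23 and 24. It carries commuting actions of $G(\BQ_p)$ and $J(\BQ_p)$, and two period maps
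\[
\pi_\GM: M_\infty\lra \CF^a\subset\CF,\qquad \pi_\HT: M_\infty\lra\check\CF^a\subset\check\CF .
\]
Here $\CF$ and $\check\CF$ are flag varieties of dimension $d$, which we regard as varieties of parabolic subgroups of $J_C$ and of $G_C$. The open subsets $\CF^a$ and $\check\CF^a$ are their basic Newton strata. The first map is a pro-\'etale $G(\BQ_p)$-torsor, and the second is a pro-\'etale $J(\BQ_p)$-torsor. Passing to the dual datum interchanges the two groups and the two maps, \cite{SW}, Corollary 23.3.2.

We fix a connected component $\BM$ of $M_\infty$. Our datum is Hodge--Newton irreducible, so that $\pi_0(M_\infty)$ is a torsor under $G(\BQ_p)/G^+$ by \cite{GLX}. The same applies to the dual datum. Hence $\BM$ is a $G^+$-torsor over $\CF^a$ and a $J^+$-torsor over $\check\CF^a$.

For $K\subset G^+$ put $M_K=\BM/K$. This is a connected smooth space without boundary, and $M_K\to\CF^a$ is \'etale and surjective. Since $\pi_\HT$ is a torsor and $K$ is compact, $J^+$ acts properly on $M_K$. Therefore $M_K\to S_K$ is a topological covering. We put $S_\infty=\Gamma\bs\BM$; it is a $K$-torsor over $S_K$.

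We will use geometric Sen theory in the following form. We trivialize the Tate twist.

\begin{proposition}\label{sen}
(i) Let $Z$ be smooth over $C$, and let $Z_\infty\to Z$ be a pro-\'etale torsor under a compact $p$-adic Lie group $K$. For each point $x$ of $Z_\infty$ with values in a complete algebraically closed field $C'$, there is a linear map
\[
\theta_x:T_xZ\lra \mathrm{Lie}(K)\otimes_{\BQ_p}C'.
\]
These maps are compatible with pullback in $Z$ and pushout in $K$. They vanish for the trivial torsor.

\smallskip

\noindent (ii) For the tower at $p$ of a local or global Shimura variety attached to an adjoint group, $\theta_x$ is injective, and its image is the Lie algebra of the unipotent radical of the parabolic subgroup $\pi_\HT(x)$.
\end{proposition}

\begin{proof}
Part (i) is \cite{RC1}, Theorem 3.3.4. Part (ii) is \cite{RC2}, Theorem 5.2.5, in the global case, and is proved in \cite{DR} in the local case.
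\end{proof}

\begin{corollary}\label{nontriv}
The $K$-torsor $S_\infty\to S_K$ is non-trivial over every smooth locally closed subspace of positive dimension.\qed
\end{corollary}

\section{Rational curves in period domains}\label{sec3}

For a point $z$ of an analytic space over $C$, let $\delta(z)$ be the transcendence degree of the residue field of $\mathcal H(z)$ over the residue field of $C$.

\begin{lemma}\label{codim}
If $z\in\check\CF\smallsetminus\check\CF^a$, then $\delta(z)\le d-2$. The same holds for $z\in\CF\smallsetminus\CF^a$.
\end{lemma}

\begin{proof}
By duality it suffices to prove the first assertion. The point $z$ lies in the Newton stratum of a non-basic class $b'\in B(G)$ with the same Kottwitz invariant as $b$. Let $\nu$ be its Newton point. By \cite{CS}, Propositions 4.2.19 and 4.2.23, we have $\delta(z)\le d-\langle2\rho,\nu\rangle$. The number $\langle 2\rho,\nu\rangle$ is the degree of the part $\fn$ of positive slopes in the adjoint isocrystal of $b'$. It is thus a positive integer, and we must show that it is not $1$.

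Suppose that it is $1$. Then $\fn$ is a simple isocrystal, so that a split torus in $J_{b'}$ acts on $\fn$ through a single character. Since $G$ is $\BQ_p$-simple, $\nu$ is non-trivial in every geometric simple factor. Hence $\fn$ and the opposite subalgebra, which is dual to it, generate the Lie algebra of $G$. As $G$ is adjoint, $J_{b'}$ acts faithfully on $\fn$. It follows that $\rk_{\BQ_p}J_{b'}\le1$.

Now the length of a maximal chain from $b$ to $b'$ in $B(G)$ is
\[
\langle\rho,\nu\rangle+\tfrac12\big(\rk_{\BQ_p}J_{b'}-\rk_{\BQ_p}J\big).
\]
This is the formula of Chai and Kottwitz \cite{Cha, K2}. See \cite{Sch}, \S3, for general quasi-split groups; an adjoint group has the same Kottwitz set as its quasi-split inner form. The length is at least $1$, and so $\rk_{\BQ_p}J=0$. This contradicts the isotropy of $J$.
\end{proof}

\begin{proposition}\label{curves}
Let $Y$ be either $\CF^a$ or $\check\CF^a$. There are a point $z_0\in Y(C)$, a closed polydisc $T$, and a morphism
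\[
e:\BP^1\times T\lra Y
\]
such that $e(\{\infty\}\times T)=z_0$, and such that the image of $e$ is a neighborhood of $z_0$.
\end{proposition}

\begin{proof}
We write $\CF$ for the ambient flag variety, and $G_C$ for the group acting on it. Since $\CF$ is rational, there is a morphism $f:\BP^1\to\CF$ with $f^*T_\CF$ ample. After composing with $u\mapsto u+u^{-1}$, we may assume that $f(0)=f(\infty)$.

We first move $f$ into $Y$. The fibers of the map $G_C\times\BP^1\to\CF$, $(g,u)\mapsto gf(u)$, have dimension $\dim G+1-d$. Choose $g\in G_C^\an$ with $\delta(g)=\dim G$. If $w$ is a point of $(G_C\times\BP^1)^\an$ over $g$, with image $z$ in $\CF$, then
\[
\dim G\le\delta(w)\le\delta(z)+\dim G+1-d .
\]
Hence $z\in Y$ by Lemma \ref{codim}. As $\BP^1$ is proper, the set of $g$ for which $gf$ lands in $Y$ is open. We have just seen that it is not empty, so it contains a point of $G(C)$. We may therefore assume that $f(\BP^1)\subset Y$.

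Put $z_0=f(\infty)$. We have $H^1(f^*T_\CF(-1))=H^1(f^*T_\CF(-2))=0$. Hence the scheme of morphisms $\BP^1\to\CF$ sending $\infty$ to $z_0$ is smooth at $f$, and evaluation at $0$ is a smooth map at $f$, cf. \cite{Ko}, II.1.7 and II.3.5. Smooth maps are open. We take for $T$ a closed polydisc around $f$, so small that all the curves it parametrizes lie in $Y$.
\end{proof}

\section{Pseudoconcavity}\label{sec4}

In this section $S$ denotes either $S_K$ or $\CF^a$.

\begin{theorem}\label{growth}
The space of global sections of any vector bundle on $S$ is finite-dimensional. Moreover, for every line bundle $\CL$ there is a constant $A_\CL$ such that, for every vector bundle $\CE$,
\[
\dim H^0(S,\CL^{k}\otimes\CE)\le A_\CL\,\rk(\CE)\,k^d\qquad\text{for all sufficiently large $k$.}
\]
\end{theorem}

We first show that the size of a section on a certain compact set is controlled by its size on a smaller one. We choose continuous metrics on $\CL$ and $\CE$.

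\begin{lemma}\label{domination}
There are non-empty compact subsets $R$ and $R'$ of $S$, with $R$ contained in the interior of $R'$, such that
\[
\sup\nolimits_{R'}\log\|s\|\le \sup\nolimits_R\log\|s\|+ck+c'
\]
for all $k\ge0$ and all $s\in H^0(S,\CL^k\otimes\CE)$. Here $c$ depends only on $\CL$, and $c'$ only on $\CE$.
\end{lemma}

\begin{proof}
We treat the case $S=S_K$. Put $Y=\check\CF^a$, and consider the two maps
\[
S\overset{q}{\longleftarrow}S_\infty\overset{\pi}{\lra}Y .
\]
Fix an open compact subgroup $J_1\subset J^+$, and put $Y'=\BM/J_1$. Then $Y'\to Y$ is \'etale and surjective. The case $S=\CF^a$ is obtained by taking $S_\infty=Y'=Y=S$ and omitting the groups in what follows.

The map $q$ is open. Since $\Gamma$ is cocompact, inverse images of compact sets under $\pi$ are compact. Let $e$ be as in Proposition \ref{curves}, let $V'$ be its image, and let $V$ be a compact neighborhood of $z_0$ in the interior of $V'$. We take $R=q(\pi^{-1}V)$ and $R'=q(\pi^{-1}V')$. For $s\neq0$ and $z\in Y$, put
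\[
\phi(z)=\sup\nolimits_{x\in\pi^{-1}(z)}\log\|s(q(x))\|,\qquad m=\sup\nolimits_{V'}\phi .
\]
We also write $\phi$ for the pullback of this function to any space over $Y$. We must bound $m-\sup_V\phi$.

\smallskip

a) \emph{The local form of $\phi$.} Let $B$ be a connected smooth affinoid with a map to $Y'$. Let $B_\infty$ be the fiber product over $Y'$ of $\BM$ with the universal profinite \'etale cover of $B$. It is affinoid perfectoid, and $\CO(B_\infty)$ is the uniform completion of a union of finite \'etale Galois algebras over $\CO(B)$, cf. \cite{SW}, Lemma 10.1.6. For $h\in\CO(B_\infty)$ and $y\in B$, let $[h](y)$ be the maximum of $|h|$ on the fiber over $y$. If $h$ is defined at finite level and has characteristic polynomial $X^n+a_1X^{n-1}+\dots+a_n$, then $[h]=\max_i|a_i|^{1/i}$. Hence, for every $h$,
\begin{equation}\label{approx}
\text{$[h]$ is a uniform limit of functions $\max\nolimits_i|a_i|^{1/i}$ with $a_i\in\CO(B)$.}
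\end{equation}

Translating $B_\infty\to\BM$ by representatives of the finite set $\Gamma\bs J^+/J_1$, we obtain finitely many maps $B_\infty\to S$. If $y\in B$ has image $z\in Y$, then $q(\pi^{-1}z)$ is the union of the images of the fiber over $y$ under these maps. The pullbacks of $\CL^\vee$ and $\CE^\vee$ under each of them are generated by finitely many global sections $\lambda_i$ and $\varepsilon_j$, by \cite{SW}, Theorem 5.2.8. By compactness, the metrics defined by these generators are comparable to the given ones. Let $\psi_B$ be the maximum of the finitely many functions $\log[(\lambda_i^k\otimes\varepsilon_j)(s)]$. Then
\begin{equation}\label{compare}
\psi_B-\kappa\le\phi\le\psi_B+\kappa\quad\text{on $B$},\qquad \kappa=c_0k+c_0',
\end{equation}
where $c_0$ depends only on $B$ and $\CL$, and $c_0'$ only on $B$ and $\CE$.

\smallskip

b) \emph{Reduction to finitely many curves.} Put $Z=\BP^1\times T$ and $Z'=Z\times_YY'$. Choose finitely many connected strictly affinoid domains $B\subset Z'$ such that the images of their topological interiors cover the compact space $Z$. Choose $\kappa$ so that \eqref{compare} holds for all of them. By \eqref{approx}, $\psi_B$ attains its maximum on the Shilov boundary of $B$. Hence
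\begin{equation}\label{start}
m-\phi(y)\le2\kappa
\end{equation}
for some $y$ in a finite set of Shilov points which does not depend on $s$, $\CL$ or $\CE$.

\smallskip

c) \emph{Propagation along a curve.} Fix such a point $y$. Let $t$ be its image in $T$, and let $C'$ be the completed algebraic closure of $\mathcal H(t)$. Since $\delta(y)=\dim T+1$, the point $y$ gives a point $y_0$ of type $2$ on the geometric fiber $\BP^1_{C'}$ of $Z$ over $t$. The geometric fibers $B_t$ are smooth affinoid curves. The images of the connected components of their interiors form an open cover of $\BP^1_{C'}$. This space is connected, and its points of type $2$ are dense. We can therefore find points $y_0,y_1,\dots,y_n$ of type $2$ with the following two properties. Any two consecutive ones lift to the same component of the interior of some $B_t$. The last one is so close to $\infty$ that $e(y_n)\in V$.

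We apply Lemma \ref{twoconst} to the lifts of $y_i$ and $y_{i+1}$. By \eqref{approx}, the inequality of that lemma also holds for $\exp\psi_B$. Together with \eqref{compare} this gives
\[
\phi(y_i)\le\vartheta\,\phi(y_{i+1})+(1-\vartheta)m+2\kappa,
\]
with $\vartheta>0$ independent of $s$, $\CL$ and $\CE$. In other words,
\[
m-\phi(y_{i+1})\le\vartheta^{-1}\big(m-\phi(y_i)+2\kappa\big).
\]
Starting from \eqref{start}, we find that $m-\phi(y_n)$ is at most a fixed multiple of $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
The space $S$ is locally \'etale over affine space. Hence it is locally isomorphic to an open subset of a smooth affine variety, cf. \cite{Be}, \S3.4. So each point of $R$ has a neighborhood $W'\subset R'$, on which $\CL$ is trivial, of the form
\[
W'=\{|x_1|\le1,\dots,|x_l|\le1\}\subset(\mathrm{Spec}\,A)^\an .
\]
Here $A$ is a smooth algebra of dimension $d$ generated by the $x_i$, and all $|x_i|<1$ at the given point. By compactness, there are finitely many such $W'$, and $\epsilon<1$ in $|C^\times|$, such that the subdomains $W=\{|x_i|\le\epsilon\}$ cover $R$.

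Choose a bounded linear section of $C\langle x_1,\dots,x_l\rangle\to\CO(W')$. Truncating power series in degree $n$ gives a linear map from $\CO(W')$ to the span in $A$ of the monomials of degree less than $n$. This span has dimension $O(n^d)$. Every $f$ in the kernel satisfies $\|f\|_W\le \mathrm{const}\cdot\epsilon^n\|f\|_{W'}$.

Let $r=\rk(\CE)$, and choose an injective map $\CE\to\CO^r$ over $W'$. On sections over $W'$ and over $W$ it is a closed embedding of Banach modules. We conclude that there is a constant $a$, independent of $\CE$, with the following property. If $\dim H^0(S,\CL^k\otimes\CE)>arn^d$, then some non-zero section $s$ satisfies
\[
\sup\nolimits_R\log\|s\|\le\sup\nolimits_{R'}\log\|s\|+n\log\epsilon+c_1k+c_1',
\]
where $c_1$ is independent of $\CE$. Since $S$ is connected, $s$ does not vanish identically on $R'$. Lemma \ref{domination} now gives $n\,|\log\epsilon|\le(c+c_1)k+c'+c_1'$. Both assertions follow.
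\end{proof}

\begin{corollary}\label{siegel}
If $f_1,\dots,f_d\in\Mer(S)$ are algebraically independent, then $\Mer(S)$ is a finite extension of $C(f_1,\dots,f_d)$.
\end{corollary}

\begin{proof}
As $S$ is smooth, we can write $f_i=s_i/s_0$ with sections $s_i$ of a line bundle $\CL$. Write $h\in\Mer(S)$ as a quotient of sections of a line bundle $\CL'$. If $1,h,\dots,h^{n-1}$ are linearly independent over $C(f_1,\dots,f_d)$, then $\CL^k\otimes\CL'^{\,n-1}$ has at least $n\binom{k+d}{d}$ independent sections. Hence $n\le d!\,A_\CL$. This bound does not depend on $h$, and we conclude by the theorem of the primitive element.
\end{proof}

\section{The field of automorphic functions}\label{sec5}

The group $G^+$ acts smoothly on the field
\[
\CK=\varinjlim\nolimits_K\Mer(S_K),
\]
and $\CK^K=\Mer(S_K)$. In the same way it acts on meromorphic tensors defined at some finite level.

\begin{proposition}\label{invariants}
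A $G^+$-invariant meromorphic section $\omega$ of $(\Omega^1)^{\otimes m}$ on the tower $(S_K)_K$ is constant if $m=0$, and is zero if $m>0$.
\end{proposition}

\begin{proof}
The fiber product $M_K\times_{\CF^a}M_K$ is the disjoint union of the Hecke correspondences $M_{K\cap gKg^{-1}}$, for $g\in K\bs G^+/K$. Hence the pullback of $\omega$ to $M_K$, together with its polar divisor, descends to $\CF^a$. The resulting tensor is $\Gamma$-invariant.

By Corollary \ref{siegel}, $\Mer(\CF^a)$ is a finite extension of the field $C(\CF)$ of rational functions. Form the characteristic polynomial of $\omega$ with respect to this extension. Its coefficients are $\Gamma$-invariant rational sections of the bundles $\mathrm{Sym}^i\big((\Omega^1_\CF)^{\otimes m}\big)$. Since $\Gamma$ is Zariski dense, they are invariant under $J(C)$, and are therefore regular. For $m=0$ they are constant. For $i,m>0$ they vanish, because the stabilizer of a point contains a copy of $\mathbb G_m$ which acts on the cotangent space by homotheties.
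\end{proof}

\begin{proposition}\label{tower}
Suppose that $\CK\ne C$, and let $K\subset G^+$ be torsion-free.

\smallskip

\noindent (i) The field $\CK^K$ is finitely generated of transcendence degree $d$, and $\CK/\CK^K$ is Galois with group $K$.

\smallskip

\noindent (ii) There is a smooth affine variety $U$ with function field $\CK^K$ whose normalization $U_\infty$ in $\CK$ is a pro-\'etale $K$-torsor over $U$.

\smallskip

\noindent (iii) Over a dense Zariski open subset $S^\circ\subset S_K$, the tautological meromorphic map is an \'etale morphism $S^\circ\to U^\an$, and the pullback of $U_\infty$ is the restriction of $S_\infty$.
\end{proposition}

\begin{proof}
By Proposition \ref{invariants}, the simple group $G^+$ acts non-trivially on $\CK$, hence faithfully. So $\CK/\CK^K$ is Galois with group $K$, for every $K$.

Let $f_1,\dots,f_r\in\CK$ be a maximal family with $df_1\wedge\dots\wedge df_r\neq0$. As $\CK$ is algebraic over $\CK^K$, we may take the $f_i$ in $\CK^K$. We claim that $r=d$. Choose a closed polydisc $\BB'\times\BB''\subset S_K$ such that $f_1,\dots,f_r$ are coordinates on $\BB'$. By maximality, every element of $\CK^K$ has vanishing derivatives along $\BB''$. It is therefore the pullback of a meromorphic function on $\BB'$.

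Let $K_n$ be a descending sequence of open normal subgroups of $K$ with trivial intersection. Let $h_n$ be a primitive element of $\CK^{K_n}$ over $\CK^K$. By Baire's theorem, there is a point $a\in\BB'(C)$ at which the minimal polynomials of all the $h_n$ have regular coefficients and non-zero discriminant. On the inverse image of $\{a\}\times\BB''$ in $S_{K_n}$, the function $h_n$ is regular and locally constant, and it separates the points of each geometric fiber. Hence all the coverings $S_{K_n}\to S_K$ split over $\{a\}\times\BB''$, and so does $S_\infty$. By Corollary \ref{nontriv}, $\BB''$ is a point. This proves the claim, and (i) follows from Corollary \ref{siegel}.

Let $\bar U$ be a smooth projective model of $\CK^K$. The meromorphic map $\varphi:S_K\dashrightarrow\bar U^\an$ is defined outside an analytic subset of codimension at least $2$. It is generically \'etale because $r=d$. Let $\Delta$ be its ramification divisor on $S_K$.

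Let $Q\subset\bar U$ be a prime divisor which ramifies in $\CK$. Its inertia group is infinite, since $K$ is torsion-free. If a prime divisor $P$ of $S_K$ dominated $Q$, then the ramification index of $Q$ in $\CK^{K_n}$ would be at most the multiplicity of $P$ in $\varphi^*Q$, because $S_{K_n}\to S_K$ is \'etale. This is impossible for large $n$. Hence $\varphi^*Q$ is supported on $\Delta$.

Suppose that there are infinitely many such $Q$. Then the homologically trivial integral combinations of them form a group of infinite rank. The line bundle of such a combination has a holomorphic connection. The logarithmic derivative of its canonical rational section is a rational $1$-form on $\bar U$, with the given combination as its residue. Locally this form is the sum of a regular form and a form $d\log f$. Its pullback therefore lies in $H^0(S_K,\Omega^1(\Delta))$. These pullbacks span a space of infinite dimension, contrary to Theorem \ref{growth}.

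So only finitely many divisors ramify, and (ii) follows by purity of the branch locus. Let $S^\circ$ be the locus where $\varphi$ is defined and \'etale, with values in $U^\an$. Regular functions on $U_\infty$ are integral over $\CO(U)$, and are therefore holomorphic on the inverse image of $S^\circ$. This gives a morphism of $K$-torsors, and proves (iii).
\end{proof}

\section{Complex uniformization}\label{sec6}

In this section we assume that $\CK\neq C$, and we fix $K$ and $U$ as in Proposition \ref{tower}. We regard $U$ as a complex variety. The torsor $U_\infty$ defines a homomorphism with dense image from the topological fundamental group,
\[
\varrho_0:\pi_1(U)\lra K\subset G_0(L).
\]

For $g\in G^+$, the inclusion and the map $f\mapsto gf$ are two embeddings of $\CK^K$ into $\CK^{K\cap gKg^{-1}}$. They define morphisms
\[
a_g,\,b_g:U_g\lra U
\]
from a smooth model $U_g$ of the larger field. After shrinking $U_g$, each of them identifies $U_g$ with an open subset of a finite \'etale cover of $U$ dominated by $U_\infty$. Once base points and paths have been chosen, we have
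\begin{equation}\label{gamma}
b_g^*\varrho_0=\gamma_g\,(a_g^*\varrho_0)\,\gamma_g^{-1}\qquad\text{for some }\gamma_g\in Kg^{-1}K .
\end{equation}
Propositions \ref{invariants} and \ref{tower}, (iii), have the following consequence. If $\omega$ is an algebraic symmetric differential on $U$ of positive degree, then
\begin{equation}\label{noinv}
a_g^*\omega=b_g^*\omega\ \text{ for all $g\in G^+$}\quad\Longrightarrow\quad\omega=0 .
\end{equation}

Let $H$ be the split adjoint group over $\BQ$ of the same type as $G_0$.

\begin{definition}
A Zariski dense representation $\varrho$ of $\pi_1(U)$ in $H$, over an algebraically closed field of characteristic zero, is \emph{Hecke stable} if $a_g^*\varrho$ and $b_g^*\varrho$ are conjugate for all $g\in G^+$.
\end{definition}

Both pullbacks are again Zariski dense, because the image of $\pi_1(U_g)$ has finite index and $H$ is connected. The conjugating element is therefore unique, and it is rational over any field of definition of $\varrho$. Zariski density is an open condition on the character variety, cf. \cite{AB}, \S8. Hence the classes of Hecke stable representations form a locally closed subvariety $\CX$, defined over $\BQ$. By \eqref{gamma}, $\varrho_0\in\CX(\bar\BQ_p)$.

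\begin{lemma}\label{bounded}
For every prime $\ell$, each $\varrho\in\CX(\bar\BQ_\ell)$ has bounded image. The variety $\CX$ is finite.
\end{lemma}

\begin{proof}
The image of $\varrho$ lies in $H(k)$ for a finite extension $k$ of $\BQ_\ell$. We use \cite{BDDM}, in the form given in \cite{DM}, Theorems A and C. There is an equivariant pluriharmonic map $u$, of logarithmic energy growth, from the universal cover of $U$ to the building of $H(k)$. These properties are preserved by pullback along morphisms of smooth quasi-projective varieties. The $(1,0)$-part of $du$ defines a multivalued logarithmic $1$-form on $U$, which depends only on $\varrho$.

The pullbacks of this multivalued form under $a_g$ and $b_g$ thus agree. Its elementary symmetric functions are algebraic symmetric differentials, and they vanish by \eqref{noinv}. So $u$ is constant, and $\varrho$ fixes a point of the building.

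In particular, $\tr\Ad\varrho(\gamma)$ is $\ell$-integral for all $\varrho\in\CX(\bar\BQ_\ell)$ and $\gamma\in\pi_1(U)$. These regular functions on $\CX$ are therefore locally constant. They determine a Zariski dense representation up to an automorphism of $H$, and so $\CX$ is finite.
\end{proof}

\begin{lemma}\label{vhs}
For $\varrho\in\CX(\BC)$, the local system $\Ad\varrho$ underlies a polarized complex variation of Hodge structure.
\end{lemma}

\begin{proof}
The irreducible local system $\Ad\varrho$ has a tame pure imaginary pluriharmonic metric. It is unique up to a scalar, and it is compatible with pullback and with tensor operations, \cite{Mo}, Chapter 25. Let $(E,\theta)$ be the associated Higgs bundle. By tameness the characteristic polynomial of $\theta$ has algebraic coefficients. By uniqueness and \eqref{noinv} they vanish, so $\theta$ is nilpotent.

For $|t|=1$, the Higgs bundle $(E,t\theta)$ with the same metric is therefore again a tame pure imaginary harmonic bundle. The Lie bracket, and the isomorphisms between the pullbacks under $a_g$ and $b_g$, are morphisms of harmonic bundles. They remain flat for the deformed connections. For $t$ near $1$ we thus obtain a continuous family $\varrho_t$ in $\CX(\BC)$. It is constant by Lemma \ref{bounded}. By uniqueness of the metric, $(E,t\theta)\simeq(E,\theta)$ as harmonic bundles, for some $t$ of infinite order. The eigenspaces of such an isomorphism give the Hodge decomposition, as in \cite{Si}, \S4.
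\end{proof}

Put $\Pi=\varrho_0(\pi_1(U))$, and let $F\subset L$ be the field generated by the traces of $\Ad\,\Pi$. By Lemma \ref{bounded}, $F$ is a number field. By Vinberg's theorem \cite{Vi}, there is an $F$-form $\bG$ of $G_0$ with $\Pi\subset\bG(F)$. Let $\fp$ be the place of $F$ induced by $L$. Then $F_\fp=L$, because $\Pi$ is dense in $K$. By Lemma \ref{bounded} again, the finitely generated group $\Pi$ is bounded at every finite place of $F$. Hence
\begin{equation}\label{level}
\Pi\subset\bG(F)\cap KK^\fp
\end{equation}
for an open compact subgroup $K^\fp=\prod_{v\ne\fp}K_v$ of the finite adelic points away from $\fp$. The elements $\gamma_g$ lie in $\bG(F)$. Let $\Lambda\subset\bG(F)$ be the group generated by them and by $\Pi$. It meets every double coset of $K$ in the non-compact group $G^+$, and so
\begin{equation}\label{index}
[\Lambda:\Pi]=\infty .
\end{equation}

For each embedding $\sigma:F\to\BC$, we have $\sigma\varrho_0\in\CX(\BC)$. By Lemma \ref{vhs}, the self-dual local system $\Ad\,\sigma\varrho_0$ has an invariant hermitian form, so that its traces are real. Thus $F$ is totally real. Let $\bG_\sigma$ be the corresponding real group, with Lie algebra $\fg_\sigma$. The Hodge decomposition of an irreducible local system is unique up to a shift of indices. Up to a scalar, the bracket is the only flat map $\Lambda^2\fg_{\sigma,\BC}\to\fg_{\sigma,\BC}$, so we can normalize the indices by requiring it to have type $(0,0)$. We obtain a real variation of Hodge structure of weight zero on $\fg_\sigma$, compatible with the bracket and polarized by the Killing form. Its period domain $D_\sigma$ is a conjugacy class of homomorphisms $h:\Res_{\BC/\BR}\mathbb G_m\to\bG_\sigma$ for which $h(i)$ defines a Cartan involution.

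Let $\Sigma$ be the set of $\sigma$ for which $\bG_\sigma(\BR)$ is not compact. Put $G_\Sigma=\prod_{\sigma\in\Sigma}\bG_\sigma(\BR)$ and $D=\prod_{\sigma\in\Sigma}D_\sigma$. By \eqref{level}, the infinite torsion-free group $\Pi$ is discrete in $G_\Sigma$; in particular $\Sigma\neq\emptyset$. Let $\wt U\to U$ be the covering with group $\Pi$. We have period maps
\[
\wt\Phi:\wt U\lra D^0,\qquad\Phi:U\lra\Pi\bs D^0,
\]
where $D^0$ is a connected component of $D$. By \eqref{gamma}, the representations $a_g^*\varrho_0$ and $b_g^*\varrho_0$ define the same covering of $U_g$. The lifts of $a_g$ and $b_g$ embed this covering in $\wt U$ as the complement of a proper analytic subset. They therefore define an isomorphism $\tau_g$ between two such open subsets of $\wt U$. By uniqueness of the Hodge decomposition,
\begin{equation}\label{equiv}
\wt\Phi\circ\tau_g=\gamma_g\circ\wt\Phi .
\end{equation}

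The next proposition contains Theorem \ref{thmC}.

\begin{proposition}\label{complexunif}
The pair $(\Res_{F/\BQ}\bG,D)$ is a Shimura datum, the group $\Pi$ is arithmetic, and $\Phi$ is a birational morphism of algebraic varieties.
\end{proposition}

\begin{proof}
By \cite{Gr}, \S9, $\Phi$ extends to a proper map $U'\to\Pi\bs D^0$ on a smooth quasi-projective variety $U'\supset U$ to which $\varrho_0$ extends. Its fibers are compact, hence algebraic, and $\varrho_0$ is trivial on them. By Proposition \ref{tower}, (iii), and Corollary \ref{nontriv}, no fiber has positive dimension at a point in the image of $S^\circ(C)$. So $\Phi$ is generically finite.

Let $X\subset D^0$ be the inverse image of $\Phi(U')$. It is an irreducible closed analytic subset of dimension $d$. By \eqref{equiv} it is stable under $\Lambda$, and hence under the closure $\bar\Lambda$ of $\Lambda$ in $G_\Sigma$. Period maps decrease distances from the Poincar\'e metric on punctured polydiscs. Therefore $\Pi\bs X$ has finite volume for an invariant hermitian metric on $D$.

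We claim that $\bar\Lambda$ contains the identity component of $G_\Sigma$. The $\Pi$-modules $\fg_\sigma$ are irreducible. They are pairwise non-isomorphic, since the traces generate $F$. Hence the identity component of $\bar\Lambda$ is $\prod_{\sigma\in\Sigma'}\bG_\sigma(\BR)^0$ for a subset $\Sigma'\subset\Sigma$. Suppose that $\Sigma''=\Sigma\smallsetminus\Sigma'$ is not empty. Then $\Lambda$ embeds as a discrete subgroup in $G_{\Sigma''}$. With the obvious notation,
\[
X=D^0_{\Sigma'}\times X'',\qquad X''\subset D^0_{\Sigma''},
\]
and $\Lambda$ acts properly discontinuously on $X''$. Choose a non-empty open subset $O\subset X''$ which meets $\lambda O$ for only finitely many $\lambda\in\Lambda$. The sets $D^0_{\Sigma'}\times\lambda O$, for $\lambda\in\Pi\bs\Lambda$, all have the same positive volume. Their disjoint union maps to $\Pi\bs X$ with bounded multiplicity. By \eqref{index}, $\Pi\bs X$ has infinite volume. This contradiction proves the claim.

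It follows that $X=D^0$. Thus the whole tangent bundle of $D^0$ is horizontal, which means that only the Hodge types $(-1,1)$, $(0,0)$ and $(1,-1)$ occur. So we have a Shimura datum. Moreover $\Pi$ has finite covolume, and it is arithmetic by \eqref{level}. By Borel's theorem \cite{Bo}, $\Phi$ is algebraic.

Finally, let $N$ be the normalization of $\Pi\bs D^0$ in $\CK^K$, and let $\wt N\to D^0$ be its pullback. The normal space $\wt N$ is connected, since it has a dense open subset in common with $\wt U$. By \eqref{equiv}, $\tau_g$ extends to an automorphism of $\wt N$ over $\gamma_g$. The branch locus in $D^0$ is therefore stable under $\bar\Lambda$, and so it is empty. Since $D^0$ is simply connected, $\Phi$ has degree one.
\end{proof}

\section{Comparison with the basic locus}\label{sec7}

We recall the uniformization theorem in the form in which we need it. It is due to Rapoport and Zink \cite{RZ} for data of PEL type. For data of abelian type see \cite{Sh}, and, without restrictions on the prime, \cite{DHKZ} and \cite{ShW}.

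\begin{theorem}\label{basicunif}
Let $(\bH,D)$ be a Shimura datum of abelian type with $\bH$ adjoint, and regard its Shimura variety as a variety over $C$. Let $(\bH_{\BQ_p},b',\mu')$ be the associated basic local datum, and let $M'_\infty$ be its local Shimura variety. Let $\bI$ be the inner twist of $\bH$ which is compact over $\BR$, equal to $J_{b'}$ over $\BQ_p$, and trivial at all other places. Then the locus in $\Sh_{K^p}$ where $\pi_\HT$ is basic is isomorphic to
\[
\bI(\BQ)\bs\big[M'_\infty\times\bH(\BA^{\infty,p})/K^p\big],
\]
compatibly with $\pi_\HT$ and with the action of $\bH(\BQ_p)$.\qed
\end{theorem}

This is usually stated for the basic part of the locus of good reduction. It is the same locus: an isoclinic $(\varphi,N)$-module has $N=0$, and the locus of good reduction is the potentially crystalline locus \cite{IM}.

From now on $G$ is of type $A$, $B$ or $C$. Every adjoint Shimura datum of one of these types is of abelian type, \cite{De}, \S2.3.

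\begin{proof}[Proof of Theorem \ref{thmB}]
Clearly (iii) implies (ii).

\smallskip

(iv)$\Rightarrow$(ii). Let $s$ be a non-zero pluricanonical form. If all the quotients $gs/s\in\CK$ were constant, they would define a character of the simple group $G^+$. Then $s$ would be invariant, contrary to Proposition \ref{invariants}. Hence $\CK\ne C$. Since $\CK$ is algebraic over $\Mer(S_K)$, this gives (ii).

\smallskip

(ii)$\Rightarrow$(i). We may shrink $K$, and so we may use the results of section \ref{sec6}. Let $\Sh$ be the Shimura variety of $(\Res_{F/\BQ}\bG,D)$. By \eqref{level} and Proposition \ref{complexunif}, $\Phi$ induces a generically \'etale morphism $U\to\Sh_{KK^\fp}$. The pullback of the $K$-torsor $\Sh_{K^\fp}$ has monodromy $\varrho_0$, and so it is $U_\infty$. After shrinking $S^\circ$, we obtain from Proposition \ref{tower} an \'etale map $S^\circ\to\Sh_{KK^\fp}^\an$, covered by a map of $K$-torsors. Let $M_K^\circ$ and $\BM^\circ$ be the inverse images of $S^\circ$ in $M_K$ and $\BM$. We thus have a $K$-equivariant and $\Gamma$-invariant map
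\[
\psi:\BM^\circ\lra\Sh_{K^\fp}.
\]

The flag variety of $\Sh$ is a product indexed by the places of $F$ over $p$. By Proposition \ref{sen}, the parabolic subgroup $\pi_\HT(x)$ has the same unipotent radical as the $\fp$-component of $\pi_\HT(\psi(x))$, for every geometric point $x$. These two parabolic subgroups are therefore equal. A minuscule cocharacter of an adjoint group is determined up to conjugacy by its parabolic subgroup. Hence the $\fp$-component of the local datum of $\Sh$ is $(G,b,\mu)$. Since $\dim\Sh=d$, the cocharacter is trivial at the other places over $p$.

By Theorem \ref{basicunif}, the basic locus of $\Sh_{K^\fp}$ is a finite disjoint union $\coprod_i\Gamma_i\bs\BM$, where the $\Gamma_i\subset J^+$ are arithmetic lattices. Here we have used the action of $J(\BQ_p)$ to identify the components of $M_\infty$ with $\BM$. We have just seen that $\psi$ lands in this locus and commutes with the maps to $\check\CF^a$. Since $\BM\to\check\CF^a$ is a $J^+$-torsor, it follows that $\psi(x)=j(x)x$ for a unique continuous map
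\[
j:\BM^\circ\lra\coprod\nolimits_i\Gamma_i\bs J^+ .
\]
This map is $K$-invariant, and so it factors through $M_K^\circ$. The latter is connected, being the complement of a proper analytic subset in a smooth connected space. The target of $j$ is totally disconnected. So $j$ is constant, say with value $\Gamma_ij_0$. The $\Gamma$-invariance of $\psi$ now says that
\[
j_0\Gamma j_0^{-1}\subset\Gamma_i .
\]
Both groups are lattices, so the index is finite, and $\Gamma$ is arithmetic.

\smallskip

(i)$\Rightarrow$(iii), (iv). This is Cherednik's interchange of invariants. Let $F$, $\fp$ and $I$ be as in Definition \ref{defarith}. Via $C\simeq\BC$, the embeddings of $L$ in $C$ correspond to certain real places $\sigma$ of $F$. Let $\mu_\sigma$ be the corresponding components of $\mu$, and put $\mu_\sigma=1$ at the other real places.

We prescribe local classes in $H^1(F_v,I)$ as follows. At $\fp$ we take the twist inverse to the one defined by $b$; it turns $J_0$ into $G_0$. At $\sigma$ we take the class of $\mu_\sigma(-1)$. At all other places we take the trivial class. The images of these classes in $\pi_1(I)_{\Gal(\bar F/F)}$ are $\pm\sum_\sigma[\mu_\sigma]$ at $\fp$, and $[\mu_\sigma]$ at $\sigma$. This group is killed by $2$, because complex conjugation acts on $\pi_1(I)$ by $-1$. So the sum of the images is zero. By \cite{K1}, Proposition 2.6, the local classes come from an inner twist $\bG$ of $I$.

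The $\mu_\sigma$ define a Shimura datum for $\Res_{F/\BQ}\bG$, whose local datum is $(G,b,\mu)$ at $\fp$ and is trivial at the other places over $p$. By the Hasse principle for adjoint groups, the group $\bI$ of Theorem \ref{basicunif} is $\Res_{F/\BQ}I$. The two identifications of $I_{F_\fp}$ with $J_0$ agree up to conjugation by $J(\BQ_p)$. Hence some finite \'etale Galois cover of $S_K$ admits an \'etale map to a smooth Shimura variety of dimension $d$. We pull back rational functions and pluricanonical forms. Taking symmetric functions and norms, we obtain (iii) and (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The geometric generic fiber of $\CN$ is a connected component of a local Shimura variety for $\mathrm{GU}_3$, cf. \cite{SW}, Lecture 24. It is finite \'etale over a space $M_K$ for the adjoint datum, equivariantly for $\mathrm{SU}_3(\BQ_p)$. For this datum, $G$ and $J$ are both isomorphic to the isotropic group $\mathrm{PU}_3$. The torsion-free group $\Gamma$ embeds in $J^+$. The characteristic polynomial of a non-constant meromorphic function on the generic fiber of $\Gamma\bs\CN$ would have a non-constant coefficient on $S_K$. So the first assertion follows from Theorem \ref{thmB}. The second follows from the first, since the generic fiber of a completion is an analytic domain in an algebraic variety.
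\end{proof}

\begin{remark}
The restriction on the type of $G$ enters only through Theorem \ref{basicunif}. The groups $J$ of rank one which it excludes are of type $D$. For these, our argument proves that $\Gamma$ is arithmetic whenever the Shimura datum of Proposition \ref{complexunif} is of abelian type.
\end{remark}

\begin{question}
Suppose that $G$ is anisotropic, that $J$ has rank one, and that $d\ge2$. Does the existence of $d$ algebraically independent meromorphic functions on $S_K$ still imply that $\Gamma$ is arithmetic?
\end{question}

Our method does not apply here, since the tower has no Hecke operators beyond a compact group. For $d=1$ the answer is negative, by Mumford's theorem.

\section{Appendix: An inequality on affinoid curves}\label{sec8}

The following is a non-archimedean form of the classical two-constants theorem.

\begin{lemma}\label{twoconst}
Let $B$ be a smooth strictly affinoid curve over a complete algebraically closed non-archimedean field. Let $x$ and $y$ be points of type $2$ in the same connected component of the interior of $B$. Then there is $\vartheta\in(0,1]$ such that
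\[
|a(y)|\le|a(x)|^\vartheta\,\|a\|_B^{1-\vartheta}\qquad\text{for all }a\in\CO(B).
\]
\end{lemma}

\begin{proof}
We may assume that $B$ is connected and that $\|a\|_B=1$. By the semistable reduction theorem, $B$ has a skeleton whose vertices include $x$, $y$ and the boundary of $B$. The complement of the skeleton is a disjoint union of open discs. Put $u=-\log|a|\ge0$. At an interior point the outgoing slopes of $u$ add up to zero, \cite{BPR}, Theorem 5.15, and those which point into a disc are non-negative. Hence $u$ is concave on the edges, and at an interior vertex its outgoing slopes along the skeleton have sum at most zero.

Let $v$ be an interior vertex, with edges of lengths $l_i$ leading to vertices $w_i$. Then
\[
u(v)\sum\nolimits_i l_i^{-1}\ge\sum\nolimits_i l_i^{-1}u(w_i).
\]
As $u\geq 0$, we get $u(v)\ge\vartheta_0u(w_i)$ for each $i$, with $\vartheta_0\in(0,1]$ depending only on the skeleton. There is a path in the skeleton from $y$ to $x$ which avoids the boundary. If it has $n$ edges, then $u(y)\ge\vartheta_0^nu(x)$, as required.
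\end{proof}

\end{document}
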